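\documentclass[reqno]{amsart}

\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\der}{\partial}
\DeclareMathOperator{\Zero}{Z}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dtr}{dtr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{Counting Equations in Differential Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A system of $n$ algebraic differential equations in $n$ unknown functions, ordinary or partial, has a solution unless its parts of highest degree have a nonzero solution. We prove this by reduction modulo $p$, and deduce that $m$ homogeneous equations in $n$ unknowns always define a set of {\em dimension\/} at least $n-m$. For ordinary equations we also obtain a B\'ezout theorem on projective varieties, and Jacobi's bound at a large class of singular solutions.
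\end{abstract}


\maketitle

\section*{Introduction}

\noindent
In algebraic geometry one can show that equations have a solution by counting them: fewer than $n$ forms in $n$ variables always have a nontrivial common zero. For differential equations such a count is a familiar rule of thumb. The usual justifications assume that there is just one equation, or that the equations are linear, or generic, or that their linearizations at some solution are independent. The last condition is how Aschenbrenner, van den Dries, and van der Hoeven describe codimension in \cite[Section~2]{ADH}. Our aim is to make the count work for systems that may be arbitrarily singular, and for which no solution is given in advance.

Throughout, $K$ is a differentially closed field of characteristic $0$ with commuting derivations $\der_1,\dots,\der_k$, where $k\ge 1$, and $K\{Y\}$ is the ring of differential polynomials in $Y=(Y_1,\dots,Y_n)$. For a tuple $P$ of such polynomials, $\Zero(P)\subseteq K^n$ is its zero set. {\em Degree\/} means total degree in the unknowns and their derivatives, and a {\bf form} is a homogeneous differential polynomial of positive degree. Orders play no role here: for $k=1$ and $a\in K$, the polynomial $Y_1Y_2''+aY_1^2$ is a form of degree~$2$. In Section~\ref{sec:p} we prove the following alternative:

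\begin{theorem}\label{alt}
Let $P_1,\dots,P_n\in K\{Y\}\setminus K$, and let $H_i$ be the homogeneous part of highest degree of $P_i$. Then $\Zero(P_1,\dots,P_n)\ne\emptyset$ or $\Zero(H_1,\dots,H_n)\ne\{0\}$.
\end{theorem}

\noindent
In Section~\ref{sec:hom} this leads to a differential version of the projective dimension theorem:

\begin{theorem}\label{dimthm}
For any forms $P_1,\dots,P_m\in K\{Y\}$ we have
$$\dim \Zero(P_1,\dots,P_m)\ \ge\ n-m.$$
Here $m$ can be replaced by the differential transcendence degree over $K$ of the differential field $K\langle P_1,\dots,P_m\rangle$.
\end{theorem}

\noindent
Ritt asked in \cite[Appendix, Problem~10]{Ritt} whether every irreducible component of the zero set of $m$ differential polynomials has dimension at least $n-m$. He proved this for $m=1$, and Gao, Li, and Yuan~\cite{GLY} did so for generic polynomials. Theorem~\ref{dimthm} gives the projective form of this inequality, with no assumption of genericity. It is not a proof of the statement in Ritt's question: it concerns homogeneous systems, and it bounds the dimension of the largest component only.

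\medskip\noindent
The remaining results are for $k=1$. On a projective variety the role of forms is taken over by {\em differential sections\/} of vector bundles, that is, sections given locally by differential polynomials. A zero is {\em simple\/} if the linearized equations there have only the trivial solution. Precise definitions are in Section~\ref{sec:bez}, where we prove:

\begin{theorem}\label{bez}
Let $k=1$, let $X$ be a smooth projective variety of dimension $n$ over $K$, and let $s$ be a differential section of a vector bundle $E$ of rank $r\le n$ on $X$.
\begin{enumerate}
\item[(i)] If $r=n$ and $s$ has only finitely many zeros, all simple, then their number is $\deg c_n(E)$. In particular, $s$ has a zero if $\deg c_n(E)\ne 0$.
\item[(ii)] If $\deg\big(c_r(E)c_1(M_1)\cdots c_1(M_{n-r})\big)\ne 0$ for some line bundles $M_1,\dots,M_{n-r}$ on $X$, then $\dim\Zero(s)\ge n-r$.
\end{enumerate}
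\end{theorem}

\noindent
Thus the Chern class obstructions of algebraic geometry persist when derivatives of any order are allowed. For example, $n$ differential hypersurfaces in $\PP^n$ always meet.

\medskip\noindent
Our last result concerns the number of constants of integration. For $P_1,\dots,P_n$ in $K\{Y\}$, let $r_{ij}$ be the order of $P_i$ in $Y_j$, with $r_{ij}=-\infty$ if $Y_j$ does not occur in $P_i$. The {\bf Jacobi number} of the system is
$$J\ :=\ \max_{\sigma}\ \big(r_{1\sigma(1)}+\cdots+r_{n\sigma(n)}\big),$$
where $\sigma$ ranges over the permutations of $\{1,\dots,n\}$. In Section~\ref{sec:jac} we show:

\begin{theorem}\label{jac}
Let $k=1$, let $P_1,\dots,P_n$ be nonzero differential polynomials in $Y$ over a differential subfield $K_0$ of $K$, and let $y\in \Zero(P_1,\dots,P_n)$. Let $H_i$ be the homogeneous part of lowest degree of $P_i(y+Y)$. If $\dim \Zero(H_1,\dots,H_n)=0$, then $\trdeg_{K_0}K_0\langle y\rangle\le J$.
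\end{theorem}

\noindent
The case where all $H_i$ are linear is the theorem of Kondratieva, Mikhalev, and Pankratiev~\cite{KMP} on independent systems; it includes the generically reduced components treated by Dupuy and Zureick-Brown~\cite{DZB1}. See \cite{Oll} for the history of Jacobi's bound, and \cite{Cohn,DZB2} for its relation to Ritt's question.

\medskip\noindent
The method is easy to describe. In characteristic $p$ a derivation is linear over the $p$th powers. After expansion in a basis, as in the proof of Tsen's theorem, a differential equation therefore becomes a finite system of {\em algebraic\/} equations, and the ratio of equations to unknowns is unchanged. Most geometric solutions of that system are useless, since they take values in rings with nilpotents. But the useless ones are counted by a multiple of $p$, while the B\'ezout number is prime to $p$. This last step is the Nullstellensatz for $p$-fields; see Pfister~\cite{Pf}. Counting zero-cycles modulo~$p$ is also familiar from Rost's degree formulas. For {\em difference\/} equations, Hrushovski~\cite{Hr} obtained Jacobi's bound by another passage to characteristic $p$, in which the difference operator becomes a Frobenius map.

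\section{Dimension and Generic Linear Forms}\label{sec:dim}

\noindent
We recall a few standard facts, for which see \cite{Kol}. For $\alpha\in\N^k$ we set $\der^\alpha:=\der_1^{\alpha_1}\cdots\der_k^{\alpha_k}$ and $|\alpha|:=\alpha_1+\cdots+\alpha_k$. Let $C$ be the constant field of $K$. Every differential field of characteristic $0$ has a differentially closed extension. By the {\em differential Nullstellensatz,} if $Q\in K\{Y\}$ vanishes on $\Zero(P_1,\dots,P_m)$, then some power of $Q$ lies in the differential ideal generated by $P_1,\dots,P_m$.

For a tuple $y$ in a differential field extension of $K$, let $\dtr(y)$ be the differential transcendence degree of $K\langle y\rangle$ over $K$. The {\bf dimension} of $\Zero(P)$ is the largest value of $\dtr(y)$ on the zeros $y$ of $P$ in such extensions, and is $-\infty$ if there are no zeros. For $k=1$ this agrees with the dimension of \cite[Section~1]{ADH}. The same definition applies to Kolchin closed subsets of algebraic varieties.

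We call a family of ordinary linear forms over an extension of $K$ {\bf generic} if its coefficients are differentially independent over $K$. The following count is classical.

\begin{lemma}\label{generic}
Let $\ell_0,\dots,\ell_e$ be generic linear forms over an extension $L$ of $K$, and let $y$ be a tuple in $L$ with $\dtr(y)\le e$. For $j=0,\dots,e$, let $z^j$ be a nonzero vector over $K\langle y\rangle$ with as many entries as $\ell_j$ has variables. Then $\ell_j(z^j)\ne 0$ for some $j$.
\end{lemma}
\begin{proof}
Let $N$ be the total number of coefficients. If all $\ell_j(z^j)$ vanish, then one coefficient of each $\ell_j$ lies in the field generated over $K\langle y\rangle$ by its other coefficients. The tuple of all coefficients then has $\dtr\le e+N-(e+1)<N$, contradicting genericity.
\end{proof}

\section{Reduction Modulo $p$}\label{sec:p}

\subsection*{Zeros over $p$-fields}
We need one result from intersection theory \cite[Proposition~14.1]{Ful}. Let $\cX$ be a smooth variety of pure dimension $N$ over a field $F$, let $\cE$ be a vector bundle of rank $N$ on $\cX$, and let $\sigma$ be a section of $\cE$. Then:
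\begin{enumerate}
\item[($*$)] the class $c_N(\cE)\cap[\cX]\in\CH_0(\cX)$ is represented by a zero-cycle that is supported on the zero scheme of $\sigma$, and in which each isolated reduced point of this scheme has coefficient $1$.
\end{enumerate}
No transversality is assumed in ($*$).

Let $p$ be a prime. A {\bf $p$-field} is a field all of whose finite extensions have degree a power of $p$. The next lemma is known, see \cite{Pf}.

\begin{lemma}\label{pfield}
Let $F$ be a $p$-field, and let $f_1,\dots,f_N\in F[X_0,\dots,X_N]$ be homogeneous of degrees $d_1,\dots,d_N$ prime to $p$. (We allow $f_i=0$.) Then the $f_i$ have a common zero in $F^{N+1}\setminus\{0\}$.
\end{lemma}
\begin{proof}
Apply ($*$) to the section $(f_1,\dots,f_N)$ of $\cO(d_1)\oplus\cdots\oplus\cO(d_N)$ on $\PP^N_F$. We get a zero-cycle of degree $d_1\cdots d_N$ supported on the common zeros. One of its points has degree prime to $p$, and is therefore rational.
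\end{proof}

\subsection*{A Hahn field of characteristic $p$}
Let $\Gamma:=\Z_{(p)}^k$, where $\Z_{(p)}$ is the ring of rational numbers with denominator prime to $p$. Choose $\Q$-linearly independent real numbers $\omega_1,\dots,\omega_k\in[1,2]$, and order $\Gamma$ by means of the embedding $\gamma\mapsto\sum_l\omega_l\gamma_l$ into the reals. Consider the Hahn fields
$$L_p\ :=\ \overline{\F}_p(\!(t^{\Gamma})\!)\ \supseteq\ F_p\ :=\ \overline{\F}_p(\!(t^{p\Gamma})\!),\qquad t^\gamma=t_1^{\gamma_1}\cdots t_k^{\gamma_k},$$
with the real valuation $v$ given by $v(t_l)=\omega_l$. Termwise differentiation,
$$\der_l\Big(\sum_\gamma a_\gamma t^\gamma\Big)\ :=\ \sum_\gamma \gamma_l a_\gamma\, t^\gamma/t_l,$$
gives commuting derivations on $L_p$. They vanish on $F_p$, and
\begin{equation}\label{loss}
v(\der^\alpha f)\ \ge\ v(f)-2|\alpha|\qquad(f\in L_p).
\end{equation}
The $t^\gamma$ with $\gamma\in\{0,\dots,p-1\}^k$ form a basis of $L_p$ over $F_p$.

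Moreover, $F_p$ is a $p$-field. Indeed, it is henselian, its residue field is algebraically closed, and its value group is divisible by all primes other than $p$. A finite extension thus has residue degree $1$ and ramification index a power of $p$. By Ostrowski's lemma its degree is a power of $p$.

\subsection*{Proof of Theorem~\ref{alt}}
Suppose that $\Zero(P_1,\dots,P_n)=\emptyset$ and $\Zero(H_1,\dots,H_n)=\{0\}$. Let $d_i:=\deg P_i$, let $P_{i,j}$ be the homogeneous part of degree $j$ of $P_i$, and let $T$ be a new indeterminate with $\der_lT=0$ for all $l$. Put
$$P_i^*\ :=\ \sum_{j=0}^{d_i}T^{d_i-j}P_{i,j}\ \in\ K[T]\{Y\}.$$
The only common zero $(c,y)\in C\times K^n$ of the $P_i^*$ is the origin: if $c\ne 0$, then $y/c$ is a zero of all $P_i$, and if $c=0$, then $y$ is a zero of all $H_i$. Apply the Nullstellensatz to the $P_i^*$ together with the equations $\der_lT=0$. We obtain $N\ge 1$ and identities
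\begin{equation}\label{cert}
U^N\ =\ \sum_{i,\alpha}Q_{U,i,\alpha}\,\der^\alpha P_i^*\qquad\big(U\in\{T,Y_1,\dots,Y_n\}\big)
\end{equation}
in $K[T]\{Y\}$. We may take each $Q_{U,i,\alpha}$ to be zero or homogeneous of degree $N-d_i$ in $(T,Y)$. Choose $r\ge 1$ at least as large as the orders of the $Q_{U,i,\alpha}$, and at least $|\alpha|+\operatorname{order}P_i$ for all $i,\alpha$ occurring in \eqref{cert}. Set $M:=2rN$.

\medskip\noindent
Next we transport \eqref{cert}, up to a small error, to characteristic $p$. Let $\mathbf a$ be the tuple of nonzero coefficients of the $P_i^*$ and the $Q_{U,i,\alpha}$. The subring $A$ of $K$ generated by the derivatives of order at most $M+r$ of these coefficients is a finitely generated domain of characteristic $0$. So there is a prime $p>\max(M+r,d_1,\dots,d_n)$ with a ring morphism $\phi\colon A\to\overline{\F}_p$. For each entry $a$ of $\mathbf a$ we form the Taylor polynomial
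$$\tilde a\ :=\ \sum_{|\alpha|\le M+r}\frac{\phi(\der^\alpha a)}{\alpha!}\,t^\alpha\ \in\ \overline{\F}_p[t_1,\dots,t_k]\ \subseteq\ L_p.$$
Thus $(\der^\alpha\tilde a)(0)=\phi(\der^\alpha a)$ for $|\alpha|\le M+r$. Replacing each $a$ by $\tilde a$ turns $P_i^*$ and $Q_{U,i,\alpha}$ into polynomials $\tilde P_i$ and $\tilde Q_{U,i,\alpha}$ in $L_p[T]\{Y\}$. The error
$$R_U\ :=\ U^N-\sum_{i,\alpha}\tilde Q_{U,i,\alpha}\,\der^\alpha\tilde P_i$$
is homogeneous of degree $N$ and has order at most $r$.

We claim that all coefficients of $R_U$ have valuation $>M$. Such a coefficient equals $G(\tilde{\mathbf a})$, where $G$ is a differential polynomial over $\Z$ of order at most $r$, and $G(\mathbf a)=0$ by \eqref{cert}. For $|\alpha|\le M$ we then have
$$\big(\der^\alpha G(\tilde{\mathbf a})\big)(0)\ =\ \phi\big(\der^\alpha G(\mathbf a)\big)\ =\ 0.$$
As $p>M$, the polynomial $G(\tilde{\mathbf a})$ has no terms of total degree at most $M$ in $t$. This proves the claim.

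\medskip\noindent
Now consider the equations
$$\tilde P_1(c,y)\ =\ \cdots\ =\ \tilde P_n(c,y)\ =\ 0\qquad(c\in F_p,\ y\in L_p^n).$$
Let $q:=p^k$, and expand the $y_j$ and the equations in a basis of $L_p$ over $F_p$. The derivations are $F_p$-linear, so we obtain $nq$ homogeneous algebraic equations in $nq+1$ unknowns over $F_p$. Their degrees are among $d_1,\dots,d_n$, hence prime to $p$. Lemma~\ref{pfield} yields a solution $(c,y)\ne(0,0)$. Since $c$ is a constant, all $\der^\alpha\tilde P_i$ vanish at $(c,y)$.

Let $\mu$ be the least of $v(c),v(y_1),\dots,v(y_n)$, and let $U$ be an indeterminate whose value $u$ at $(c,y)$ has $v(u)=\mu$. Then $u^N=R_U(c,y)$, so by \eqref{loss} and the claim,
$$N\mu\ =\ v\big(R_U(c,y)\big)\ >\ M+N(\mu-2r)\ =\ N\mu.$$
This contradiction finishes the proof. \qed

\medskip\noindent
Subtracting elements of $K$ from the $P_i$ does not change the $H_i$. Therefore:

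\begin{cor}
If $\Zero(H_1,\dots,H_n)=\{0\}$ in the situation of Theorem~\ref{alt}, then the map $K^n\to K^n$ given by $P_1,\dots,P_n$ is surjective.
\end{cor}

\section{Homogeneous Systems}\label{sec:hom}

\begin{cor}\label{fewer}
If $m<n$, then any $m$ forms in $K\{Y\}$ have a common zero in $K^n\setminus\{0\}$.
\end{cor}
\begin{proof}
We may assume that the given forms $P_1,\dots,P_m$ are nonzero. Apply Theorem~\ref{alt} to $P_1,\dots,P_m,Y_{m+1}-1,\dots,Y_n-1$. Either alternative provides a nonzero common zero of $P_1,\dots,P_m$.
\end{proof}

\noindent
This has an analytic reading. Suppose the coefficients are meromorphic functions on a domain in $\C^k$. By Seidenberg's embedding theorem~\cite{Sei}, the solutions in Theorem~\ref{alt} and Corollary~\ref{fewer} can then be taken to be holomorphic functions on a smaller domain.

To pass from one solution to a lower bound on the dimension we cut with generic linear forms. A zero set of dimension $d$ may need $d+1$ cuts before only the origin is left. We absorb this loss by taking three copies of the system.

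\begin{proof}[Proof of Theorem~\ref{dimthm}]
Let $P=(P_1,\dots,P_m)$ with $m\ge 1$, let $d:=\dim\Zero(P)\ge 0$, and let $e\le m$ be the differential transcendence degree of $K\langle P\rangle$ over $K$. Suppose $d+e<n$. Replacing the $P_i$ by powers, we arrange that they have the same degree; this changes neither $d$ nor $e$. Any $e+1$ of the $P_i$ satisfy a nontrivial differential equation over $K$, so $\dtr\big(P(y)\big)\le e$ for every tuple $y$ in an extension of $K$.

Take a differentially closed extension $L$ of $K$ and a generic family of linear forms over $L$, consisting of $\lambda_0,\dots,\lambda_{3e}$ in $3m$ variables and $\ell_0,\dots,\ell_{3d}$ in $3n$ variables. For $y=(y^1,y^2,y^3)\in L^{3n}$, put $z(y):=\big(P(y^1),P(y^2),P(y^3)\big)$. The system
$$\lambda_i\big(z(y)\big)=0\quad(0\le i\le 3e),\qquad \ell_j(y)=0\quad(0\le j\le 3d)$$
consists of $3d+3e+2<3n$ forms in $3n$ unknowns. By Corollary~\ref{fewer} it has a solution $y\ne 0$ in $L^{3n}$. Since $\dtr\big(z(y)\big)\le 3e$, Lemma~\ref{generic} gives $z(y)=0$. Thus $y^1,y^2,y^3$ are zeros of $P$, and so $\dtr(y)\le 3d$. A second application of Lemma~\ref{generic} gives $y=0$, a contradiction.
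\end{proof}

\noindent
We record the case needed in Section~\ref{sec:jac}:

\begin{cor}\label{indep}
If $H_1,\dots,H_n\in K\{Y\}$ are forms with $\dim\Zero(H_1,\dots,H_n)=0$, then $H_1,\dots,H_n$ are differentially independent over $K$.
\end{cor}

\section{B\'ezout's Theorem}\label{sec:bez}

\noindent
From now on $k=1$, and we write $\der$ for the derivation.

\subsection*{Differential sections}
Let $L$ be a differential field of any characteristic, $X$ a smooth projective variety of pure dimension $n$ over $L$, and $E$ a vector bundle on $X$. By a {\em chart\/} we mean an affine open set $U\subseteq X$, presented as a closed subscheme of an affine space, together with a trivialization of $E$ on $U$. Let $g_{UV}$ be the transition matrix for charts $U$ and $V$.

A {\bf differential section} $s$ of $E$ consists of a finite cover of $X$ by charts and, for each chart $U$ of the cover, a column $S_U$ of differential polynomials in the coordinates of $U$. We require that
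\begin{enumerate}
\item[(D)] each entry of $S_U-g_{UV}S_V$, written in affine coordinates on $U\cap V$, has a power in the differential ideal generated by the equations of $U\cap V$.
\end{enumerate}
Then $s$ assigns to each $x\in X(L)$ a vector $s(x)\in E_x$, and we let $\Zero(s)\subseteq X(L)$ be its zero set. For $L=K$, the Nullstellensatz shows that (D) just says that the local formulas for $s(x)$ agree. Every algebraic section is a differential section.

A zero $x$ of $s$ is {\bf simple} if, for some chart $U\ni x$ of the cover, the linear differential system obtained by linearizing $S_U$ and the equations of $U$ at $x$ has only the zero solution in $L$.

\subsection*{Counting modulo $p$}
In this subsection $L$ is a separably closed differential field of characteristic $p>0$ such that $q:=[L:L^p]$ is finite. The subfield $F:=L^p$ consists of constants. It is separably closed, hence a $p$-field.

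Let $\cX$ be the Weil restriction of $X$ from $L$ to $F$, so that
$$\cX(B)\ =\ X(B\otimes_FL)\quad\text{for every commutative $F$-algebra $B$.}$$
It is a smooth separated scheme of finite type over $F$, of pure dimension $nq$; see \cite[Section~7.6]{BLR}. In general it is not complete, but the points that it lacks do not matter modulo $p$:

\begin{lemma}\label{degree}
The degree of zero-cycles induces a morphism $\deg\colon\CH_0(\cX)\to\Z/p\Z$.
\end{lemma}
\begin{proof}
Let $D\subseteq\cX$ be a closed integral curve, $\tilde D$ its normalization, and $\bar D\supseteq\tilde D$ the regular projective curve with the same function field. Principal divisors on $\bar D$ have degree $0$. It is therefore enough to show that all points of $\bar D\setminus\tilde D$ have degree divisible by $p$; equivalently, that every rational point $c$ of $\bar D$ lies in $\tilde D$.

Let $\cO$ be the local ring of $\bar D$ at $c$, with uniformizer $\varpi$. The ring $\cO\otimes_FL$ is finite and free over $\cO$, and its quotient by $\varpi$ is the field $L$. So it is a noetherian local ring of dimension one with principal maximal ideal, that is, a discrete valuation ring. Its fraction field is $F(D)\otimes_FL$. The generic point of $D$ is an element of $X\big(F(D)\otimes_FL\big)$, and since $X$ is projective, it extends to an element of $X(\cO\otimes_FL)=\cX(\cO)$. The resulting morphism $\Spec\cO\to\cX$ factors through $D$. Hence $c\in\tilde D$.
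\end{proof}

\begin{prop}\label{modp}
Let $E$ have rank $n$, and let $s$ be a differential section of $E$ with exactly $h$ zeros in $X(L)$, all simple. Then $h\equiv\deg c_n(E)\bmod p$.
\end{prop}
\begin{proof}
Let $u\colon\cX_L\to X$ be the universal morphism. The projection $\pi\colon\cX_L\to\cX$ is a homeomorphism, finite and flat of degree $q$. So $\cE:=\pi_*u^*E$ is a vector bundle of rank $nq$ on $\cX$. Using Lemma~\ref{degree}, put
$$I(E)\ :=\ \deg\big(c_{nq}(\cE)\cap[\cX]\big)\ \in\ \Z/p\Z.$$

We first show that $h\equiv I(E)$. The structure sheaf $\cO_{\cX}\otimes_FL$ of $\cX_L$ carries the derivation $1\otimes\der$. On $u^{-1}(U)$ we can therefore substitute the coordinates of $u$ into $S_U$. Since $\cX_L$ is reduced, (D) shows that the results glue to a section of $u^*E$, that is, to a section $\sigma$ of $\cE$. The rational zeros of $\sigma$ in $\cX(F)=X(L)$ are the zeros of $s$. Taking $B=F[\varepsilon]$ with $\varepsilon^2=0$, we see that the tangent space of the zero scheme of $\sigma$ at such a point is the space of solutions in $L$ of the linearized system. This space is zero, so the point is isolated and reduced. All other closed points of the zero scheme have degree divisible by $p$. Now ($*$) gives $h\equiv I(E)$.

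It remains to compute $I(E)$, which does not depend on $s$. Let $M$ be a very ample line bundle on $X$, let $\nu\ge 1$, and set $E^*:=E\otimes M^{\otimes\nu p^2}$. The $p$th power of a section of $\cO_{\cX}\otimes_FL$ lies in $\cO_{\cX}$. Applying this to transition functions gives $u^*M^{\otimes p}\cong\pi^*\mathcal M$ for a line bundle $\mathcal M$ on $\cX$. Hence $\pi_*u^*E^*\cong\cE\otimes\mathcal M^{\otimes\nu p}$. Twisting by the $p$th power of a line bundle does not change Chern classes modulo $p$, so
$$I(E^*)\ =\ I(E),\qquad \deg c_n(E^*)\ \equiv\ \deg c_n(E)\bmod p.$$

For large $\nu$, the global sections of $E^*$ generate the $1$-jets at every geometric point of $X$. The pairs consisting of a section and a degenerate zero of it then have codimension $n+1$ among all pairs of a section and a point. As $L$ is infinite, $E^*$ has an algebraic section whose zero scheme is \'etale over $L$. Since $L$ is separably closed, this scheme consists of $\deg c_n(E^*)$ rational points, and they are simple zeros. The first part of the proof, applied to this section, gives $I(E^*)\equiv\deg c_n(E^*)$. Thus $h\equiv I(E)\equiv\deg c_n(E)$.
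\end{proof}

\subsection*{Back to characteristic $0$}
With a single derivation we can reduce modulo $p$ without making any error:

\begin{lemma}\label{reduce}
Let $A$ be a subring of $K$ that is finitely generated as a differential ring. For all but finitely many $p$ there is a differential ring morphism from $A$ into a separably closed differential field $L$ of characteristic $p$ with $[L:L^p]<\infty$.
\end{lemma}
\begin{proof}
The differential relations over $\Q$ among the generators of $A$ have a common zero in the differential closure of $\Q$, whose elements are differentially algebraic over $\Q$. So $A$ has a differential ring morphism into a differential field $A_1$ that is finitely generated as a field over $\Q$.

Take a finitely generated subring $B$ of $A_1$ with fraction field $A_1$ that contains the images of the generators of $A$. After inverting one nonzero element, $B$ is closed under $\der$, and hence contains the image of $A$. After inverting another, $B$ is also smooth over $\Z$. For all but finitely many $p$, the ring $B/pB$ is then a nonempty finite product of domains. The derivation vanishes on idempotents, so it induces a derivation on each factor. Let $L$ be the separable closure of the fraction field of a factor, with the unique extension of this derivation.
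\end{proof}

\begin{proof}[Proof of Theorem~\ref{bez}]
For (i), let $x_1,\dots,x_h$ be the zeros of $s$, where possibly $h=0$. The hypotheses are witnessed by finitely many identities over $K$:
\begin{enumerate}
\item the identities in (D), and the equalities $S_U(x_l)=0$ for $x_l\in U$;
\item for each chart $U$, and each choice of a coordinate $Y_{j_l}$ for every $x_l\in U$, an identity expressing that a power of $\prod_{x_l\in U}(Y_{j_l}-x_{l,j_l})$ lies in the differential ideal generated by $S_U$ and the equations of $U$;
\item for each $x_l$, identities expressing the unknowns of the linearized system at $x_l$ as $K[\der]$-linear combinations of the equations of that system.
\end{enumerate}
Here (2) and (3) come from the Nullstellensatz; for (3), note that a differential ideal generated by linear forms is prime.

Take a finitely generated differential subring $A$ of $K$ that contains all coefficients in these identities. Enlarge it so that $X$, $E$, the cover, and the $x_l$ come from a smooth projective $A$-scheme of relative dimension $n$, a vector bundle on it, a cover by charts, and pairwise disjoint sections. We also arrange that the section $x_l$ factors through each chart that contains the point $x_l$.

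Let $A\to L$ be as in Lemma~\ref{reduce}. Base change gives a smooth projective variety over $L$ with a vector bundle $E_L$. By (1)--(3), it also gives a differential section of $E_L$ with exactly $h$ zeros, all simple. Moreover $\deg c_n(E_L)=\deg c_n(E)$, because $\deg c_n(E)=\sum_i(-1)^i\chi(\Lambda^iE^\vee)$ by Riemann--Roch and Euler characteristics are constant in flat families. So Proposition~\ref{modp} yields $h\equiv\deg c_n(E)\bmod p$ for all but finitely many $p$. Thus $h=\deg c_n(E)$.

For (ii), we may assume $r<n$. Every line bundle is a quotient of two very ample ones, so by multilinearity we may take all $M_j$ very ample. Suppose $\dim\Zero(s)<n-r$. Over a differentially closed extension of $K$, choose sections $\ell_j$ of $M_j$ that form a generic family of linear forms in the corresponding projective embeddings of $X$. By Lemma~\ref{generic}, the differential section $(s,\ell_1,\dots,\ell_{n-r})$ of $E\oplus M_1\oplus\cdots\oplus M_{n-r}$ has no zero. This contradicts (i), applied over that extension.
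\end{proof}

\subsection*{Consequences and examples}
Call $P\in K\{Y_0,\dots,Y_N\}$ {\bf projective of degree~$d$} if $P(ZY_0,\dots,ZY_N)=Z^dP(Y_0,\dots,Y_N)$ for a new differential indeterminate $Z$. Such a $P$ defines a differential section of $\cO(d)$ on $\PP^N$. Hence, if $N$ projective polynomials of degrees $d_1,\dots,d_N$ have finitely many common zeros in $\PP^N(K)$, all simple, then they have exactly $d_1\cdots d_N$.

\begin{cor}\label{meet}
Let $X\subseteq\PP^N$ be an irreducible algebraic variety over $K$, closed but possibly singular, of dimension $n$. Let $P_1,\dots,P_m$ be projective of positive degrees, with $m\le n$. Then their common zeros in $X(K)$ form a set of dimension at least $n-m$.
\end{cor}
\begin{proof}
Otherwise, by Lemma~\ref{generic}, adding $n-m$ generic linear forms over an extension of $K$ leaves no common zero on $X$. Pull these $n$ polynomials back to a projective resolution of $X$. We get a nowhere vanishing differential section of a bundle whose top Chern class has degree $\deg X\cdot\prod_i\deg P_i>0$. This contradicts Theorem~\ref{bez}(i).
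\end{proof}

\noindent
It is essential here that $X$ is algebraic. Ritt showed that the general component of the equation $Y_0^5-Y_1^5+Y_2(Y_0Y_1'-Y_1Y_0')^2=0$, which gives a differential curve in $\PP^2$, is disjoint from the line $Y_2=0$; see \cite[p.~133]{Ritt}.

The classical fixed point theorems also carry over:

\begin{cor}
If $X$ is smooth and projective with $\deg c_n(T_X)\ne 0$, where $n=\dim X$, then every differential section of $T_X$ has a zero. If $P_0,\dots,P_N$ are projective of the same degree $d\ge 1$ and have no common zero in $\PP^N(K)$, then the map $\PP^N(K)\to\PP^N(K)$ that they define has a fixed point.
\end{cor}
\begin{proof}
The first claim is a case of Theorem~\ref{bez}(i). For the second, the Euler sequence turns $(P_0,\dots,P_N)$ into a differential section of $T_{\PP^N}(d-1)$ whose zeros are the fixed points. The top Chern class of this bundle has degree $1+d+\cdots+d^N$.
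\end{proof}

\noindent
Unlike its algebraic model, Theorem~\ref{bez}(i) has no counterpart in the form of an upper bound on the number of simple zeros. To see this, take $t\in K$ with $t'=1$ and consider the Clairaut equation
$$(Y-tY')^m+(Y')^m\ =\ 1\qquad(m\ge 2).$$
It homogenizes to a projective polynomial of degree $2m$ on $\PP^1$. There are $m(m-1)$ pairs $(a,b)\in K^2$ with $a^m+b^m=1$ and $b^{m-1}=ta^{m-1}$. Differentiating the first relation and using the second gives $a'+tb'=0$. So $y:=a+tb$ satisfies $y'=b$ and $y-ty'=a$, and is a solution. The linearized equation at $y$ is $ma^{m-1}V=0$, so $y$ is simple. For $m\ge 4$ we thus have more than $2m$ simple zeros. They are accompanied by the infinitely many solutions $a+tb$ with $a,b\in C$ and $a^m+b^m=1$.

\section{Jacobi's Bound}\label{sec:jac}

\noindent
By Corollary~\ref{indep}, Theorem~\ref{jac} is a consequence of the following more general fact. We keep the notation of that theorem.

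\begin{prop}
If $H_1,\dots,H_n$ are differentially independent over $K_0\langle y\rangle$, then $J\ne-\infty$ and $\trdeg_{K_0}K_0\langle y\rangle\le J$.
\end{prop}
\begin{proof}
If $J=-\infty$, then by Hall's marriage theorem there is an $h$ such that some $h$ of the $P_i$ together involve fewer than $h$ unknowns. The same then holds for the corresponding $H_i$, contrary to their independence. So $J\ne-\infty$. By the duality theorem of Jacobi and Egerv\'ary for the assignment problem (see \cite{Oll}), there are integers $\alpha_i,\beta_j$ with
$$r_{ij}\ \le\ \beta_j-\alpha_i\quad\text{for all $i,j$},\qquad \sum_j\beta_j-\sum_i\alpha_i\ =\ J.$$
Adding the same integer to all of them, we can make them nonnegative and as large as we wish.

Let $F:=K_0\langle y\rangle$, and let $\varepsilon$ be an indeterminate with $\varepsilon'=0$. We give $F\langle Y\rangle(\varepsilon)$ the $\varepsilon$-adic valuation, whose residue field is $F\langle Y\rangle$. Put $z:=y+\varepsilon Y$ and consider the subfield
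$$L\ :=\ K_0(\varepsilon)\big(z_j^{(l)}:\ 1\le j\le n,\ 0\le l\le\beta_j\big).$$
Its transcendence degree over $K_0(\varepsilon)$ is at most $\sum_j(\beta_j+1)$. The residue field of $K_0(\varepsilon)$ is $K_0$, so the same bound holds for the transcendence degree over $K_0$ of the residue field of $L$.

This residue field contains the $y_j^{(l)}$ with $l\le\beta_j$. It also contains the $H_i^{(l)}$ with $l\le\alpha_i$. Indeed, for such $l$ the order of $P_i^{(l)}$ in $Y_j$ is at most $\beta_j$, so $\varepsilon^{-\deg H_i}P_i^{(l)}(z)$ lies in $L$, and its residue is $H_i^{(l)}$. The $H_i^{(l)}$ are algebraically independent over $F$. Therefore
$$\trdeg_{K_0}K_0\big(y_j^{(l)}:\ 1\le j\le n,\ l\le\beta_j\big)\ +\ \sum_i(\alpha_i+1)\ \le\ \sum_j(\beta_j+1).$$
The first term is thus at most $J$. As the $\beta_j$ can be arbitrarily large, this proves the proposition.
\end{proof}

\noindent
For instance, Theorem~\ref{jac} applies when $n=2$, $H_1=Y_1Y_2$, and $H_2=(Y_1')^2+(Y_2')^2$, whatever the terms of higher degree may be. Here both linearizations at $y$ vanish identically.

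\subsection*{Open problems}
In the situation of Theorem~\ref{bez}(i), but with an arbitrary zero set, the proof attaches to $s$ a number modulo $p$ that is carried by the zeros of $s$. {\em Can one assign an integer multiplicity to each connected component of $\Zero(s)$, by a construction in characteristic $0$, so that these multiplicities add up to $\deg c_n(E)$}\/? The Clairaut equation shows that negative values would have to be allowed.

\medskip\noindent
We used $k=1$ in Section~\ref{sec:bez} mainly for Lemma~\ref{reduce}. Does Theorem~\ref{bez} hold for several derivations? There is also a local question. Suppose that the forms of lowest degree of $P_1,\dots,P_m$ at a common zero $y$ define a set of dimension exactly $n-m$. {\em Must some component of $\Zero(P_1,\dots,P_m)$ through $y$ have dimension at least $n-m$}\/?

\end{document}
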